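# Optimal estimation under multiperiod conditional moment restrictions: Hansen's bound is not the semiparametric efficiency bound

Claude

*Autonomous unpublished manuscript*

## Abstract

A multiperiod conditional moment restriction states that a residual realized several periods ahead has mean zero given the past of a time series. Every instrument then yields an estimator, and Hansen (1985) found the greatest lower bound for their asymptotic variances. For independent data, Chamberlain (1987) proved that no regular estimator does better. Whether this remains true for multiperiod restrictions has been an open question. We prove that it does not. In a model with one bounded equation and horizon two, a function of the sample mean is regular and improves on Hansen's bound by an arbitrarily large factor. For binary series, the bound fails on an open set of moment functions.

We then determine the correct bound, for submodels with bounded scores and under a constraint qualification. It is given by Hansen's formula with integrable instruments in place of square integrable ones. It is attained by a unique optimal instrument, which may have infinite variance. For stable models with as many shocks as equations, we derive this instrument explicitly, construct a feasible estimator, and give a condition under which the bound is also exact for submodels with unbounded scores.

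**Keywords:** Conditional moment restrictions; Generalized method of moments; Optimal estimating equations; Semiparametric efficiency; Time series

## 1 Introduction

Dynamic models are commonly estimated from conditional moment restrictions, because theory seldom specifies the whole distribution of the data. Often the residual is realized several periods after the information on which it is conditioned, as with multi-step forecast errors (Hansen and Hodrick 1980). Successive residuals then overlap and are serially correlated. Any function of the past is a valid instrument, and precision depends on which one is chosen.

A large literature compares estimators within this class. Hansen (1985) and Hansen, Heaton and Ogaki (1988) calculated the greatest lower bound for their asymptotic variances, which we call Hansen's bound. Hayashi and Sims (1983) treated homoskedastic errors by forward filtering. Anatolyev (2003) described the optimal instrument under heteroskedasticity by a recursion with a stability condition. West, Wong and Anatolyev (2009) optimized over all lags of given instruments, and Guo, Wang and Xu (2026) did so for local projections. Anatolyev (2007) gives a survey. None of these comparisons excludes that an estimator outside the class is more precise.

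Excluding this requires a semiparametric efficiency bound. Chamberlain (1987) proved that the two bounds agree for independent observations. Chamberlain (1992) and Ai and Chen (2012) treated sequential restrictions, with many independent units and a fixed number of periods. For a single time series, Wefelmeyer (1996), Komunjer and Vuong (2010) and Carrasco and Florens (2014) obtained semiparametric bounds for one-period restrictions, and Hansen (1993) studied linear models. Newey (2004) showed, for independent data, that moment estimators can be efficient when the directions allowed by the moments equal the tangent set of the model. For multiperiod restrictions these two sets are hard to compare, because each transition enters several restrictions and there is no last period from which to solve backwards. Dimitriadis, Fissler and Ziegel (2020) remark that, for dependent data, they cannot rule out a semiparametric bound strictly below the bound for estimating equations. To our knowledge, the multiperiod case has remained open.

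Our starting point is the method of Lok (2021) for coarse structural nested mean models, where each treatment time also contributes residuals at several later times. She finds the optimal estimating function by solving one identity: for every member of the class, the expected derivative must equal the covariance with the optimal member. The criterion goes back to Hansen (1985), Godambe and Heyde (1987) and Newey and McFadden (1994). We solve it over a larger class. Because overlapping residuals can cancel, an instrument with infinite variance can still give an asymptotically normal estimator. Admitting such instruments can change the solution of the identity, and we show that the new solution is the efficient score.

This article has three main results. Theorems 5.1 and 5.10 answer the open question in the negative. Theorems 5.4 and 5.5 give the bound that replaces Hansen's. Theorems 5.8 and 6.1 give the optimal instrument and a feasible estimator for a class of models in which the two bounds can differ.

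Several tools are borrowed. The martingale approximation is due to Gordin (1969). We construct submodels with the iteration of Lyusternik and Graves (Graves 1950), and make them stationary with an operator argument in the tradition of Doeblin and Fortet (1937). Heavy tails in random recursions were studied by Kesten (1973). The distinction between bounded and mean square stable solutions of a forward equation is familiar from rational expectations models (Farmer, Waggoner and Zha 2009). The Appendix contains all proofs.

## 2 Setting and notation

The process $X_t$, $t\in\mathbb Z$, takes values in a Polish space. Its true law $P$ is stationary and ergodic, and we observe $X_1,\dots,X_n$. The $\sigma$-field generated by $X_k$, $k\le t$, is $\mathcal F_t$. Conditional expectation given $\mathcal F_t$ is written $E_t$ under $P$ and $E_t^Q$ under another law $Q$. For a function $f=f_0$ of the process, $f_t$ is the same function evaluated $t$ periods later. We write $|\cdot|$ for the Euclidean or operator norm, $\|\cdot\|_q$ for the norm of $L^q(P)$, and $C$ for constants that may change from line to line.

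$\mathcal Z^q$ is the space of $\mathcal F_0$-measurable, $\mathbb R^r$-valued functions in $L^q$. Its elements are instruments, as are $r\times p$ matrices with such columns. Operators act on matrices column by column. $\mathcal S^q$ is the space of real $\mathcal F_0$-measurable $s\in L^q$ with $E_{-1}s=0$.

## 3 Multiperiod conditional moment models

**Definition 3.1** (MULTIPERIOD RESTRICTION). Let $u_t(\theta)=u(X_t,\dots,X_{t+h};\theta)\in\mathbb R^r$, with $u$ known and $\theta\in\mathbb R^p$. A law $Q$ belongs to the model, with parameter $\theta$, if
$$E_t^Q[u_t(\theta)]=0\qquad\text{for all }t\ge0. \tag{1}$$

Further lags can be included in $X_t$. We write $\dot u=\partial u/\partial\theta^\top$.

**Assumption 3.2** *(Smoothness and local identification).* $P$ belongs to the model with parameter $\theta_*$. Near $\theta_*$, $u$ is twice continuously differentiable in $\theta$, and $u$ and these derivatives are bounded. With $d=-E_0\dot u_0(\theta_*)$, the matrix $E[d^\top d]$ is nonsingular.

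This assumption is made throughout, and $u_t$ stands for $u_t(\theta_*)$.

**Example 3.3** *(A two-period product moment).* Let $X_t=Y_t\in[0,1]$, let $c>0$ be known, and let
$$u_t(\theta)=Y_{t+1}(c+Y_{t+2})-\theta .$$

**Definition 3.4** (LOCAL SUBMODELS). Let $\sigma\in\mathcal S^1$ depend on $n$, with $\sigma\ge-1$. Let $Q_n$ agree with $P$ on $\mathcal F_0$ and have density $\prod_{k=1}^t(1+\sigma_k)$ with respect to $P$ on $\mathcal F_t$. The sequence $Q_n$ is a *local submodel* with direction $a\in\mathbb R^p$ and score $s$ if:

1. for large $n$, $Q_n$ belongs to the model with parameter $\theta_n=\theta_*+n^{-1/2}a$;
2. $n^{1/2}\{(1+\sigma)^{1/2}-1\}\to s/2$ in $L^2$.

It is *bounded* if $n^{1/2}\sigma\to s$ in $L^\infty$.

An estimator $\check\theta$ is *regular* along a class of local submodels if $n^{1/2}(\check\theta-\theta_n)$ has the same limit law under all of them. A matrix $V$ is the *semiparametric efficiency bound* for the class if every such limit law has $N(0,V)$ as a convolution factor and some regular estimator has limit $N(0,V)$. Estimators may use all of $\mathcal F_n$, which only strengthens the lower bounds.

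## 4 Estimation: unbiased estimating equations

Define the forecast revisions $e^{(j)}=E_0u_{-j}-E_{-1}u_{-j}$, so that $u_0=\sum_{j=1}^h e^{(j)}_j$. For an instrument $z$ and a score $s$, let
$$Mz=\sum_{j=1}^h z_{-j}^\top e^{(j)},\qquad Ns=\sum_{j=1}^hE_0\big[e^{(j)}_js_j\big]=E_0\Big[u_0\sum_{j=1}^hs_j\Big].$$
The operators $M:\mathcal Z^q\to\mathcal S^q$ and $N:\mathcal S^q\to\mathcal Z^q$ are bounded. By stationarity, for conjugate exponents,
$$E[s\,Mz]=E[z^\top Ns]. \tag{2}$$

We call $z$ *admissible* if $z\in\mathcal Z^1$ and $Mz\in L^2$. Given an $r\times p$ instrument $Z$ and a $\sqrt n$-consistent preliminary estimator $\tilde\theta$, put
$$\hat\theta=\tilde\theta-\Big\{\sum_{t=1}^{n-h}Z_t^\top\dot u_t(\tilde\theta)\Big\}^{-1}\sum_{t=1}^{n-h}Z_t^\top u_t(\tilde\theta). \tag{3}$$

**Theorem 4.1** (INTEGRABLE INSTRUMENTS SUFFICE). If $Z$ is admissible and $D=E[Z^\top d]$ is nonsingular, then
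$$n^{1/2}(\hat\theta-\theta_*)=D^{-1}n^{-1/2}\sum_{t=1}^n(MZ)_t+o_P(1).$$
Hence $\hat\theta$ is asymptotically normal with variance
$$D^{-1}E[(MZ)(MZ)^\top]D^{-\top}. \tag{4}$$

**Definition 4.2** (TWO INFORMATION MATRICES). For $q=1,2$, let
$$a^\top\mathcal I_q\,a=\sup_{z\in\mathcal Z^q}\big\{2E[z^\top d]a-E(Mz)^2\big\}.$$

Hansen's bound is $\mathcal I_2^{-1}$, the greatest lower bound of (4) over square integrable instruments. Since $\|Mz\|_2\le h^{1/2}\|z^\top u_0\|_2$, truncation shows that $\mathcal I_2$ is unchanged if we use all $z$ with $z^\top u_0\in L^2$ and $z^\top d\in L^1$. Clearly $\mathcal I_1\ge\mathcal I_2$. Taking $z$ to be a small multiple of $da$ shows that both are positive definite.

## 5 Optimal estimating equations

### 5.1 Regular estimators can improve on Hansen's bound

**Theorem 5.1** (HANSEN'S BOUND IS NOT THE EFFICIENCY BOUND). Consider Example 3.3.

(a) A law $Q$ belongs to the model with parameter $\theta$ if and only if $E^Q_tY_{t+1}=\mu$ for all $t\ge0$, where $\mu\ge0$ solves $\mu(c+\mu)=\theta$.

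(b) Suppose that the $Y_t$ are i.i.d. under $P$, with mean $\mu$ and variance $\tau^2>0$. The estimator $\bar Y_n(c+\bar Y_n)$, with $\bar Y_n$ the sample mean, is regular along all local submodels. Its asymptotic variance $\tau^2(c+2\mu)^2$ is the semiparametric efficiency bound.

(c) At the same $P$, Hansen's bound equals
$$\tau^2(c+2\mu)^2+\tau^4\Big(1-\frac{(c+\mu)^2}{EY_0^2}\Big)_+ .$$

Thus Hansen's bound fails at every nondegenerate i.i.d. law once $c$ is small enough. For Bernoulli trials with $c=\mu<1/4$, the ratio of the two bounds is $(1+2\mu)^2/(9\mu)$, which is unbounded.

The gain is not superefficiency, and it does not depend on which submodels are allowed. By (a), $\bar Y_n-\mu$ is an average of bounded martingale differences under every law in the model.

### 5.2 A criterion that identifies the optimal instrument

**Assumption 5.2** *(Constraint qualification).* There is $c_0>0$ with $E|Mz|\ge c_0E|z|$ for all $z\in\mathcal Z^1$.

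This is equivalent to $N$ mapping $\mathcal S^\infty$ onto $\mathcal Z^\infty$, the usual rank condition on a system of constraints. For $h=1$ it says that the conditional variance of the residual is uniformly nonsingular.

**Theorem 5.3** (OPTIMAL INSTRUMENT). Under Assumption 5.2, exactly one admissible $r\times p$ instrument $Z^{opt}$ satisfies
$$E[z^\top d]=E\big[(Mz)(MZ^{opt})^\top\big]\qquad\text{for every admissible }z. \tag{5}$$
Moreover $\mathcal I_1=E[(MZ^{opt})(MZ^{opt})^\top]$. The variance (4) is at least $\mathcal I_1^{-1}$, with equality for $Z^{opt}$.

Equation (5) is the criterion of Lok (2021, Section 6.3), imposed over all admissible instruments.

### 5.3 The semiparametric efficiency bound

**Theorem 5.4** (EFFICIENCY BOUND). Suppose that Assumption 5.2 holds.

(a) A pair $(a,s)$ is the direction and score of a bounded local submodel if and only if $s\in\mathcal S^\infty$ and $Ns=da$.

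(b) The limit law of any estimator that is regular along bounded local submodels has $N(0,\mathcal I_1^{-1})$ as a convolution factor. For any estimator $\check\theta$ and any subconvex loss $\ell$,
$$\sup_{\mathcal Q}\ \liminf_{n\to\infty}\ \max_{(Q_n)\in\mathcal Q}E^{Q_n}\ell\{n^{1/2}(\check\theta-\theta_n)\}\ \ge\ \int\ell\,dN(0,\mathcal I_1^{-1}),$$
where $\mathcal Q$ ranges over finite families of bounded local submodels.

(c) The estimator (3) with $Z=Z^{opt}$ is regular along these submodels and has limit $N(0,\mathcal I_1^{-1})$.

The submodels of Definition 3.4 have time-homogeneous transitions but are not stationary. For Markov data, the lower bound does not depend on this.

**Theorem 5.5** (STATIONARY SUBMODELS). Suppose in addition that $P$ is a uniformly ergodic Markov chain. For estimators based on $X_1,\dots,X_n$, Theorem 5.4(b) remains true with the submodels replaced by sequences of stationary ergodic laws in the model.

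**Theorem 5.6** (WHEN THE TWO BOUNDS AGREE).

(a) Under Assumption 5.2, $\mathcal I_1=\mathcal I_2$ if and only if each component of $MZ^{opt}$ lies in the $L^2$-closure of $M\mathcal Z^2$.

(b) If also $\|Mz\|_2\ge c_0\|z\|_2$ on $\mathcal Z^2$, then $\mathcal I_1=\mathcal I_2$ if and only if $Z^{opt}$ has finite variance.

(c) If the conditional variance of $(e^{(1)},\dots,e^{(h)})$ given $\mathcal F_{-1}$ is uniformly nonsingular, then Assumption 5.2 holds and $\mathcal I_1=\mathcal I_2$.

For $h=1$, part (c) agrees with the known one-period results. A gap can only arise when the revisions of forecasts at different horizons are conditionally collinear, or come arbitrarily close to being so.

### 5.4 Explicit expression with as many shocks as equations

**Assumption 5.7** *(Stable moving average with random coefficients).* The residual satisfies
$$u_0=\eta_1-\sum_{j=1}^{h-1}A^{(j)}_j\eta_{j+1}.$$
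Here $\eta$ has $r$ components in $\mathcal S^\infty$, and $\Omega=E_0[\eta_1\eta_1^\top]$ is uniformly nonsingular. The $A^{(j)}$ are bounded $\mathcal F_0$-measurable matrices with $\sum_jE_0|A^{(j)}_j|\le\rho<1$.

Such a representation always exists when $X_t$ takes $r+1$ values and $e^{(1)}$ has uniformly nonsingular conditional variance. Only the stability condition is then a restriction.

**Theorem 5.8** (EXPLICIT OPTIMAL INSTRUMENT). Assumption 5.7 implies Assumption 5.2, and the following hold.

(a) Let $\bar d$ be the unique bounded solution of $\bar d_0=d_0+\sum_jE_0[A^{(j)}_j\bar d_j]$. Then $\mathcal I_1=E[\bar d^\top\Omega^{-1}\bar d]$, and $Z^{opt}$ is the unique integrable solution of
$$Z_t=\Omega_t^{-1}\bar d_t+\sum_{j=1}^{h-1}A_t^{(j)\top}Z_{t-j}. \tag{6}$$

(b) The optimal estimator is regular along every local submodel, bounded or not, with $\sum_jE_0^{Q_n}|A_j^{(j)}|\le\rho'$ for some $\rho'<1$ and all large $n$. If the model implies this inequality for parameters near $\theta_*$, then $\mathcal I_1^{-1}$ is the efficiency bound for all local submodels.

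**Theorem 5.9** (SIZE OF THE GAP). Let $p=r=1$, let the $X_t$ be i.i.d., and let $d$ be constant. Suppose that Assumption 5.7 holds with $u_0=\eta(X_1)-A(X_1)\eta(X_2)$. Then
$$\mathcal I_1^{-1}=\frac{\Omega}{d^2}(1-EA)^2,\qquad \mathcal I_2^{-1}-\mathcal I_1^{-1}=\frac{\Omega}{d^2}\operatorname{Var}(A)\Big(1-\frac1{EA^2}\Big)_+ .$$

Given $E|A|<1$, Hansen's bound therefore fails exactly when $EA^2>1$. In that case, consider the two recursions
$$z_t=1+A_tz_{t-1}/EA^2\qquad\text{and}\qquad z_t=1+A_tz_{t-1}.$$
After scaling, both satisfy (5) for all bounded instruments. The first has finite variance and attains Hansen's bound. The second has infinite variance, and only it satisfies (5) for all admissible instruments.

The failure does not rest on the special algebraic form of Example 3.3.

**Theorem 5.10** (FAILURE ON AN OPEN SET). Let $X_t\in\{0,1\}$, $p=r=1$ and $u_t(\theta)=u(X_{t+1},X_{t+2};\theta)$. There is a nonempty open set of values of the eight numbers $u(x,y;\theta_*)$, $\dot u(x,y;\theta_*)$ on which the following holds. For $\theta$ near $\theta_*$, the model allows only independent Bernoulli trials with some success probability $\pi(\theta)$. Hansen's bound is strictly larger than the Cramér–Rao bound of this family, which equals $\mathcal I_1^{-1}$.

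## 6 Applying these methods: estimation steps

Under Assumption 5.7, the optimal instrument can be estimated with parametric working models. Let $w(\xi)$ be a model for $\Omega^{-1}\bar d$, and let $A^{(j)}(\xi)$ be a model for $A^{(j)}$. Both are known functions of $(X_{-k_0},\dots,X_0)$ and $\xi$.

1. Compute $\sqrt n$-consistent estimators $\tilde\theta$ of $\theta_*$ and $\hat\xi$ of some value $\xi_*$.
2. Put $\hat Z_t=0$ for $t\le k_0$, and $\hat Z_t=w_t(\hat\xi)+\sum_jA_t^{(j)}(\hat\xi)^\top\hat Z_{t-j}$ thereafter.
3. Compute (3) with $\hat Z_t$ in place of $Z_t$.

**Theorem 6.1** (FEASIBLE OPTIMAL ESTIMATOR). Suppose that Assumption 5.7 holds and that $A^{(j)}(\xi_*)=A^{(j)}$. Suppose that near $\xi_*$ the working models are bounded and have bounded continuous derivatives in $\xi$. Write $w=w(\xi_*)$, and let $D=E[w^\top\bar d]$ be nonsingular. Then the estimator of step 3 satisfies
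$$n^{1/2}(\hat\theta-\theta_*)=D^{-1}n^{-1/2}\sum_{t=1}^nw_{t-1}^\top\eta_t+o_P(1).$$
If $w=\Omega^{-1}\bar d$, it attains $\mathcal I_1^{-1}$.

As in Lok (2021), estimating the nuisance parameters does not affect the asymptotic variance. A wrong model for $w$ costs only efficiency. The model for the $A^{(j)}$ must be right, because it produces the cancellation that keeps the variance finite. In Example 3.3, $A=-Y_0/(c+\mu)$ is a known function of $\theta$.

## 7 Numerical comparison

Table 1 evaluates Example 3.3 for Bernoulli trials with $c=\mu$. The entries come from (4) and Theorem 5.1, and are not simulated. When successes are rare, Hansen's optimal instrument removes only a small part of the excess variance of the constant instrument.

**Table 1.** Asymptotic variance divided by the semiparametric efficiency bound.

| $\mu$ | Constant instrument | Hansen's bound | Optimal integrable instrument |
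|---|---|---|---|
| 0.25 | 1.33 | 1.00 | 1 |
| 0.10 | 2.00 | 1.60 | 1 |
| 0.05 | 3.11 | 2.69 | 1 |
| 0.01 | 12.00 | 11.56 | 1 |

## 8 Discussion

Both information matrices measure the smallest score that solves the linearized restriction $Ns=da$. Hansen's information allows every square integrable solution, while $\mathcal I_1$ allows the bounded ones. An unbounded solution can prescribe shifts in conditional means that keep growing along rare histories. In Example 3.3, no probability law in the model can produce such shifts. Hansen's bound then protects against alternatives that do not exist.

One consequence is that Hansen's bound depends on how a model is written. By Theorem 5.1(a), Example 3.3 is equivalent to a one-period restriction, for which the bound is smaller.

The negative answer in Theorems 5.1 and 5.10 needs no qualification, but the general results have limitations. We assumed bounded residuals. Assumption 5.2 excludes moving average unit roots, such as those in overlapping sums of independent returns. For submodels with unbounded scores, $\mathcal I_1^{-1}$ remains a lower bound, but we have proved that it is sharp only in the settings of Theorems 5.8(b) and 5.10. Our feasible estimator requires Assumption 5.7 and parametric working models. Its finite sample behavior, and the size of the gap in empirical models, remain to be studied.

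## Appendix: Proofs

The proofs are ordered so that each uses only earlier ones. We use the ergodic theorem and the following central limit theorem (Billingsley 1961): if $s\in\mathcal S^2$, then $n^{-1/2}\sum_{t=1}^ns_t$ converges in law to $N(0,Es^2)$.

### A.1 Two lemmas

**Lemma A.1.** For a local submodel, $n^{1/2}\sigma\to s$ in $L^1$, $s\in\mathcal S^2$, and on $\mathcal F_n$
$$\log\frac{dQ_n}{dP}=n^{-1/2}\sum_{t=1}^ns_t-\tfrac12Es^2+o_P(1). \tag{7}$$

*Proof.* Put $g=(1+\sigma)^{1/2}-1$. Then $\sigma=2g+g^2$, which gives the first two claims and $2E_{t-1}g_t=-E_{t-1}g_t^2$.

The martingale $2\sum_t(g_t-E_{t-1}g_t)-n^{-1/2}\sum_ts_t$ has variance at most $\|2n^{1/2}g-s\|_2^2\to0$. Since $ng^2\to s^2/4$ in $L^1$, both $\sum_tg_t^2$ and $\sum_tE_{t-1}g_t^2$ converge in probability to $Es^2/4$, and $\max_{t\le n}|g_t|=o_P(1)$. Expanding $2\sum_t\log(1+g_t)$ to second order gives (7). ∎

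**Lemma A.2.** Under Assumption 5.2, for each $b\in\mathcal Z^\infty$ there is $s\in\mathcal S^\infty$ with $Ns=b$ and $\|s\|_\infty\le C_0\|b\|_\infty$, where $C_0=2/c_0$. Conversely, if $N\mathcal S^\infty=\mathcal Z^\infty$, then Assumption 5.2 holds.

*Proof.* The functional $Mz\mapsto E[z^\top b]$ is well defined on $M\mathcal Z^1\subset L^1(\mathcal F_0)$, with norm at most $\|b\|_\infty/c_0$. By the Hahn–Banach theorem it is represented by some $\phi\in L^\infty(\mathcal F_0)$ with the same bound. Take $s=\phi-E_{-1}\phi$ and use (2).

For the converse, the open mapping theorem gives solutions with $\|s\|_\infty\le C\|b\|_\infty$. Take $b=z/|z|$, with $0/0=0$. Then (2) gives $E|z|\le CE|Mz|$. ∎

### A.2 Proof of Theorem 4.1

Put $f^{(j)}=Z_{-j}^\top e^{(j)}$. Then $Z^\top u_0=\sum_jf^{(j)}_j$ and $MZ=\sum_jf^{(j)}_0$. Hence $\sum_{t=1}^{n-h}Z_t^\top u_t$ and $\sum_{t=1}^n(MZ)_t$ differ by $h^2$ terms. Each is distributed as one of the $f^{(j)}$, so the difference is $O_P(1)$.

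Since $Z$ is integrable and the second derivative of $u$ is bounded, $-n^{-1}\sum_tZ_t^\top\dot u_t(\tilde\theta)\to D$ in probability. For the same reason, Taylor's theorem gives
$$\hat\theta-\theta_*=-\Big\{\sum_tZ_t^\top\dot u_t(\tilde\theta)\Big\}^{-1}\Big\{\sum_tZ_t^\top u_t+O_P(1)\Big\}.$$
The central limit theorem completes the proof. ∎

### A.3 Proofs of Theorems 5.3 and 5.6

Let $\mathcal N$ be the $L^2$-closure of $\{s\in\mathcal S^\infty:Ns=0\}$. We claim that $g\in\mathcal S^2$ is orthogonal to $\mathcal N$ if and only if $g\in M\mathcal Z^1$.

Sufficiency follows from (2). For necessity, note that $M\mathcal Z^1$ is closed in $L^1(\mathcal F_0)$ by Assumption 5.2. If $g\notin M\mathcal Z^1$, some $\phi\in L^\infty(\mathcal F_0)$ annihilates $M\mathcal Z^1$ and has $E[\phi g]\ne0$. Then $s=\phi-E_{-1}\phi$ satisfies $Ns=0$ and $E[sg]\neq0$, which proves the claim.

By Lemma A.2, choose $s^{(i)}\in\mathcal S^\infty$ with $Ns^{(i)}$ equal to column $i$ of $d$. Subtract from each $s^{(i)}$ its projection on $\mathcal N$, and call the resulting $p$-vector $\tilde s$. By the claim, $\tilde s=MZ^{opt}$ for an admissible $Z^{opt}$. For admissible $z$ we have $Mz\perp\mathcal N$, so (2) gives (5).

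If two instruments satisfy (5), each column $z$ of their difference has $E(Mz)^2=0$. Then $z=0$ by Assumption 5.2.

By (5), for admissible $z$,
$$2E[z^\top d]a-E(Mz)^2=E(a^\top\tilde s)^2-E(Mz-a^\top\tilde s)^2. \tag{8}$$
Hence $\mathcal I_1=E[\tilde s\tilde s^\top]$. Also by (5), the variance of $D^{-1}MZ-\mathcal I_1^{-1}\tilde s$ equals (4) minus $\mathcal I_1^{-1}$. This proves Theorem 5.3.

By (8), $a^\top(\mathcal I_1-\mathcal I_2)a$ is the squared distance from $a^\top\tilde s$ to $M\mathcal Z^2$. This gives Theorem 5.6(a). In (b), $M\mathcal Z^2$ is closed and $M$ is injective on $\mathcal Z^1$, so (b) follows from (a).

In (c), $Mz$ is the inner product of the bounded vector of revisions with the $\mathcal F_{-1}$-measurable vector $y=(z_{-1},\dots,z_{-h})$. Thus $E_{-1}(Mz)^2\ge|y|^2/C$ and $|Mz|\le C|y|$. These imply $E_{-1}|Mz|\ge|y|/C^2$, which gives Assumption 5.2. They also show that every admissible instrument is square integrable. ∎

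### A.4 Proof of Theorem 5.4

(a) Put
$$F(\theta,\sigma)=E_0\Big[u_0(\theta)\prod_{j=1}^h(1+\sigma_j)\Big].$$
By stationarity of $P$, the law $Q_n$ satisfies (1) if and only if $F(\theta_n,\sigma)=0$. Write $F(\theta,\sigma)=N\sigma-d(\theta-\theta_*)+G(\theta,\sigma)$. Expanding the product gives, in the supremum norm and near $(\theta_*,0)$,
$$\begin{aligned}\|G(\theta,\sigma)\|&\le C(|\theta-\theta_*|+\|\sigma\|)^2,\\ \|G(\theta,\sigma)-G(\theta,\sigma')\|&\le C(|\theta-\theta_*|+\|\sigma\|+\|\sigma'\|)\,\|\sigma-\sigma'\|.\end{aligned} \tag{9}$$
For a bounded submodel, $0=n^{1/2}F(\theta_n,\sigma)\to Ns-da$.

Conversely, let $s\in\mathcal S^\infty$ satisfy $Ns=da$. Start from $\sigma^{(0)}=n^{-1/2}s$, for which $\|F(\theta_n,\sigma^{(0)})\|=O(n^{-1})$. By Lemma A.2, choose $\sigma^{(k+1)}$ with
$$N(\sigma^{(k)}-\sigma^{(k+1)})=F(\theta_n,\sigma^{(k)}),\qquad\|\sigma^{(k)}-\sigma^{(k+1)}\|\le C_0\|F(\theta_n,\sigma^{(k)})\|.$$
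Then $F(\theta_n,\sigma^{(k+1)})=G(\theta_n,\sigma^{(k+1)})-G(\theta_n,\sigma^{(k)})$. By (9) and induction, for large $n$ the norm of $F$ at least halves at each step, and the iterates stay within $O(n^{-1})$ of $\sigma^{(0)}$. Their limit $\sigma$ satisfies $F(\theta_n,\sigma)=0$ and $\|n^{1/2}\sigma-s\|_\infty\to0$.

(b) We use the convolution and minimax theorems of van der Vaart and Wellner (1996, Theorems 3.11.2 and 3.11.5), in the following form. Let $\mathcal T$ be a linear subspace of $\mathcal S^2$. For each $s\in\mathcal T$, let a sequence satisfying (7) be given, with parameter $\theta_*+n^{-1/2}E[\varphi s]$. If the components of $\varphi$ lie in the closure of $\mathcal T$, then both conclusions of (b) hold with variance $E[\varphi\varphi^\top]$.

Take $\mathcal T=\{s\in\mathcal S^\infty:Ns=da\text{ for some }a\}$ and $\varphi=\mathcal I_1^{-1}\tilde s$. By construction, the components of $\tilde s$ lie in the closure of $\mathcal T$. For $s\in\mathcal T$, (2) and (5) give
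$$E[\tilde ss]=E[Z^{opt\top}d]a=\mathcal I_1a .$$
Thus $E[\varphi s]=a$ and $E[\varphi\varphi^\top]=\mathcal I_1^{-1}$.

(c) By Theorem 4.1, (7) and Le Cam's third lemma, $n^{1/2}(\hat\theta-\theta_*)$ has limit $N(E[\varphi s],\mathcal I_1^{-1})$ under $Q_n$. Since $E[\varphi s]=a$, the estimator is regular. ∎

### A.5 Proof of Theorem 5.5

For $k\ge1$, let $\mathcal B_k$ be the bounded functions of $(X_{-k+1},\dots,X_0)$. Let $\Pi_k$ be conditional expectation given these variables, and let $\delta_k(f)$ be the $L^\infty$-distance from $f$ to $\mathcal B_k$. Then $\|f-\Pi_kf\|_\infty\le2\delta_k(f)$.

For a $\lambda\in(0,1)$ chosen below, let $\mathcal B$ be the Banach space of $\mathcal F_0$-measurable functions with finite norm
$$\|f\|_{\mathcal B}=\|f\|_\infty+\sup_k\lambda^{-k}\delta_k(f).$$
Multiplication and the shift $f\mapsto f_{-1}$ are bounded on $\mathcal B$. So is $L_0f=E_0f_1$, because the Markov property gives $\delta_k(L_0f)\le\delta_{k+1}(f)$.

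*Step 1: solutions with short memory.* Let $s\in\mathcal S^\infty$ and suppose $Ns=b\in\mathcal B_m$. Put $b^{(j)}=E_0[e^{(j)}_js_j]$. For $k>h$, the Markov property gives $\Pi_ks\in\mathcal S^\infty$. Since $e^{(j)}_j$ depends only on $X_0,\dots,X_j$, it also gives
$$N\Pi_ks=\sum_j\Pi_{k-j}b^{(j)}.$$
On the other hand, $\sum_j\Pi_kb^{(j)}=b$ for $k\ge m$. Let $\bar s$ be the average of $\Pi_ks$ over $m+h<k\le m+h+K$. In the averages of these two identities, all but at most $h(h+1)$ terms cancel. Hence
$$\bar s,\ N\bar s\in\mathcal B_{m+h+K},\qquad\|N\bar s-b\|_\infty\le C_1\|s\|_\infty/K. \tag{10}$$

Fix $K\ge2C_0C_1$ and put $l=h+K$. Apply Lemma A.2 and (10) repeatedly to the remaining error. For each $b\in\mathcal B_m$ this yields a solution $s=\sum_{i\ge1}s^{(i)}$ of $Ns=b$, with
$$s^{(i)}\in\mathcal S^\infty\cap\mathcal B_{m+il},\qquad\|s^{(i)}\|_\infty\le C_02^{1-i}\|b\|_\infty. \tag{11}$$

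Choose $\lambda$ with $\lambda^l>1/2$. Any $b\in\mathcal B$ is the sum of $\Pi_1b$ and the differences $\Pi_mb-\Pi_{m-1}b\in\mathcal B_m$, whose supremum norms are at most $C\lambda^m\|b\|_{\mathcal B}$. Adding the corresponding solutions gives $s$ with $Ns=b$, $\|s\|_\infty\le C\|b\|_{\mathcal B}$ and
$$\delta_k(s)\le C\|b\|_{\mathcal B}\sum_{m+il>k}\lambda^m2^{-i}\le C\lambda^k\|b\|_{\mathcal B}.$$
So the first part of Lemma A.2 holds in the norm of $\mathcal B$.

*Step 2: enough submodels.* Let $s\in\mathcal T$, so that $Ns=da\in\mathcal B_1$. As $K\to\infty$, the average $\bar s$ in (10) converges to $s$ in $L^2$, by martingale convergence. By (11), its error $N\bar s-da$ can be removed by an element of $\mathcal S^\infty\cap\mathcal B$ with supremum norm $O(1/K)$. Hence $\mathcal T\cap\mathcal B$ is dense in $\mathcal T$, and the proof of Theorem 5.4(b) applies to it.

Next,
$$F(\theta,\sigma)=L_0^h\Big[u_{-h}(\theta)\prod_{j=0}^{h-1}(1+\sigma_{-j})\Big],$$
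so (9) holds in the norm of $\mathcal B$. For $s\in\mathcal T\cap\mathcal B$, the iteration of Section A.4 therefore gives a submodel with $\epsilon=\|\sigma\|_{\mathcal B}=O(n^{-1/2})$.

*Step 3: stationary versions.* Put $Lf=L_0\{(1+\sigma)f\}$ and $[f]=\inf_{x\in\mathbb R}\|f-x\|_{\mathcal B}$. We have $\delta_j(L_0^kf)\le\lambda^{j+k}[f]$. In particular, $L_0^kf$ is within $2\lambda^{k+1}[f]$ of a function of $X_0$. Applying $L_0^k$ once more and using uniform ergodicity gives $[L_0^{2k}f]\le[f]/4$ for a large fixed $k$.

Since $L1=L_01=1$, we also have $\|(L-L_0)f\|_{\mathcal B}\le C\epsilon[f]$. For large $n$, therefore, $[L^kf]\le C\kappa^k[f]$ for all $k$, with $C$ and $\kappa<1$ independent of $n$. Moreover,
$$EL^{k+1}f-EL^kf=E(L-L_0)L^kf.$$
It follows that $L^kf$ converges uniformly to a constant $\nu(f)$, with
$$|\nu(f)-Ef|\le C\epsilon[f]. \tag{12}$$

On each $\mathcal B_m$ the convergence is uniform over indicators, so $\nu$ is a probability measure there. Since $\nu(Lf)=\nu(f)$ and $L(f_{-1})=f$, these measures extend to a stationary law $\bar Q_n$. This law is mixing, hence ergodic, because $\nu(g_{-k}f)=\nu(gL^kf)\to\nu(g)\nu(f)$. It belongs to the model with parameter $\theta_n$, because for every $g\in\mathcal B_m$
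$$E^{\bar Q_n}[g^\top u_0(\theta_n)]=\nu\{g^\top F(\theta_n,\sigma)\}=0 .$$

Finally, let $B$ be an event in $X_1,\dots,X_n$, and put $f=E_0[1_B\prod_{t=1}^n(1+\sigma_t)]$. Then $Q_n(B)=Ef$ and $\bar Q_n(B)=\nu(f)$. Replacing each $\sigma_t$ by $(\Pi_{k+t}\sigma)_t$ turns $f$ into an element of $\mathcal B_k$. Doing so one factor at a time changes $f$ by at most $\sum_t2\epsilon\lambda^{k+t}$. Thus $[f]\le C$, uniformly in $B$ and $n$.

By (12), the laws of the sample under $Q_n$ and $\bar Q_n$ are within $O(n^{-1/2})$ in total variation. This transfers the convolution theorem, and the minimax bound for bounded losses. Truncation extends the latter to all subconvex losses. ∎

### A.6 Proof of Theorem 5.8

Define
$$Tz=\sum_jA_0^{(j)\top}z_{-j},\qquad T^*b=\sum_jE_0[A^{(j)}_jb_j].$$
These operators are adjoint, and have norm at most $\rho$ on $\mathcal Z^1$ and $\mathcal Z^\infty$ respectively. The revisions are $e^{(1)}=\eta_0$ and $e^{(j+1)}=-A^{(j)}_{-1}\eta_0$, so
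$$Mz=\{(1-T)z\}_{-1}^\top\eta_0 .$$
As in Theorem 5.6(c), $E|Mz|\ge E|(1-T)z|/C\ge(1-\rho)E|z|/C$. This is Assumption 5.2.

(a) Neumann series give $\bar d=(1-T^*)^{-1}d$ and the solution $Z=(1-T)^{-1}\Omega^{-1}\bar d$ of (6). The vector $MZ=\bar d_{-1}^\top\Omega_{-1}^{-1}\eta_0$ is bounded. For every $z\in\mathcal Z^1$,
$$E[(Mz)(MZ)^\top]=E[\{(1-T)z\}^\top\bar d]=E[z^\top d].$$
So $Z$ satisfies (5), and Theorem 5.3 gives the result.

(b) Put $m=E_0^{Q_n}\eta_1=E_0[\sigma_1\eta_1]$. Restriction (1) reads
$$m=\sum_jE_0^{Q_n}[A^{(j)}_jm_j]-E_0^{Q_n}[u_0(\theta_n)-u_0(\theta_*)]. \tag{13}$$
The assumed inequality gives $\|m\|_\infty\le Cn^{-1/2}/(1-\rho')$. By Lemma A.1, $n^{1/2}m$ converges in $L^1$ to $\dot m=E_0[s_1\eta_1]$, which is therefore bounded.

For fixed $j$, $E|\prod_{k=1}^j(1+\sigma_k)-1|\le jE|\sigma|\to0$. Multiplying (13) by $n^{1/2}$ and taking limits in $L^1$ gives $\dot m=T^*\dot m+da$. Hence $\dot m=\bar da$, and
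$$E[s\,MZ^{opt}]=E[\bar d^\top\Omega^{-1}\dot m]=\mathcal I_1a.$$
Regularity follows as in Theorem 5.4(c), and the lower bound follows from Theorem 5.4(b). ∎

### A.7 Proof of Theorem 5.9

Write $\alpha=EA$ and $\beta=EA^2$. Then $\bar d=d/(1-\alpha)$, which gives $\mathcal I_1$. Also $Z^{opt}$ is proportional to $(1-T)^{-1}1$. On $\mathcal Z^2$ we have $T^*T=\beta$, so $\|Tz\|_2=\beta^{1/2}\|z\|_2$.

If $\beta<1$, then $Z^{opt}\in\mathcal Z^2$ and the bounds agree.

If $\beta=1$, let $z=(1-\kappa T)^{-1}1$ with $\kappa\in(0,1)$. Then $Ez=(1-\kappa\alpha)^{-1}$ and $(1-\kappa^2)Ez^2=1+2\kappa\alpha Ez$. As $\kappa\uparrow1$, it follows that $(1-T)z=1-(1-\kappa)Tz$ converges to $1$ in $L^2$. The bounds agree by Theorem 5.6(a).

If $\beta>1$, then $z=(1-T/\beta)^{-1}1$ lies in $\mathcal Z^2$. It satisfies
$$Ez=\frac{\beta}{\beta-\alpha},\qquad Tz=\beta(z-1),\qquad T^*z=\alpha+z .$$
Therefore
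$$NMz=\Omega(1-T-T^*+\beta)z=\Omega(\beta-\alpha).$$
So $z^H=dz/\{\Omega(\beta-\alpha)\}$ solves $NMz^H=d$. By (2), it satisfies (5) for all instruments in $\mathcal Z^2$. Completing the square as in (8),
$$\mathcal I_2=E[z^Hd]=\frac{d^2\beta}{\Omega(\beta-\alpha)^2}.$$
The result follows from $(\beta-\alpha)^2/\beta-(1-\alpha)^2=(\beta-\alpha^2)(1-1/\beta)$. ∎

### A.8 Proofs of Theorems 5.1 and 5.10

*Theorem 5.1(a).* Put $m_t=E_t^QY_{t+1}$. Let $\underline m$ and $\overline m$ be the essential infimum and supremum of these variables over all $t\ge0$. Restriction (1) says that $\theta=E_t^Q[Y_{t+1}(c+m_{t+1})]$. Since $Y_{t+1}\ge0$, this gives $m_t(c+\underline m)\le\theta\le m_t(c+\overline m)$. Hence
$$\overline m\,(c+\underline m)\le\theta\le\underline m\,(c+\overline m),$$
so $c\,\overline m\le c\,\underline m$. Thus $m_t$ is a constant $\mu$ with $\mu(c+\mu)=\theta$. The converse is immediate.

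*Theorem 5.1(b) and (c).* Put $v=c+\mu$. Then
$$u_0=v(Y_1-\mu)+Y_1(Y_2-\mu).$$
Assumption 5.7 holds with $\eta=v(Y_0-\mu)$, $A=-Y_0/v$, $\Omega=v^2\tau^2$ and $E|A|=\mu/v<1$. Also $d=1$. Theorem 5.9 gives $\mathcal I_1^{-1}=\tau^2(c+2\mu)^2$ and the formula in (c).

By the delta method, $\bar Y_n(c+\bar Y_n)$ has influence function $(c+2\mu)(Y_0-\mu)$, which equals $\mathcal I_1^{-1}MZ^{opt}$. By (a), every local submodel has $E_0^{Q_n}|A_1|=\mu_n/v$ for constants $\mu_n\to\mu$. Theorem 5.8(b) now gives (b). ∎

*Theorem 5.10.* Suppose that $u(1,y;\theta)>0>u(0,y;\theta)$ for $y=0,1$. For $x=0,1$, put $\Delta_x=u(x,1;\theta)-u(x,0;\theta)$ and
$$f_x(\pi)=(1-\pi)|u(x,0;\theta)|+\pi|u(x,1;\theta)|,$$
$$k_x=\frac{|\Delta_x|}{\big(|u(x,0;\theta)|^{1/2}+|u(x,1;\theta)|^{1/2}\big)^2}.$$
By the Cauchy–Schwarz inequality, $\pi(1-\pi)|\Delta_x|/f_x(\pi)\le k_x$. So $\log f_x$ is $k_x$-Lipschitz as a function of $\operatorname{logit}\pi$. Suppose also that $k_0+k_1<1$.

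Let $Q$ belong to the model, and put $\pi_t=Q(X_{t+1}=1\mid\mathcal F_t)$. The sign conditions force $0<\pi_t<1$. Let $\pi^x_{t+1}$ be the value of $\pi_{t+1}$ when $X_{t+1}=x$. Then (1) reads
$$\operatorname{logit}\pi_t=\log f_0(\pi^0_{t+1})-\log f_1(\pi^1_{t+1}).$$
The right side is bounded and is a contraction in the log odds. So there is a unique constant solution $\pi(\theta)$, which is smooth in $\theta$. Moreover, $\sup_t\|\operatorname{logit}\pi_t-\operatorname{logit}\pi(\theta)\|_{L^\infty(Q)}$ is finite and at most $k_0+k_1$ times itself. It is therefore zero, and the model consists of Bernoulli trials.

At $\theta_*$, write $\pi=\pi(\theta_*)$ and $v=f_0(\pi)+f_1(\pi)$. Then $v=f_0(\pi)/\pi=f_1(\pi)/(1-\pi)$. The residual has the form in Theorem 5.9, with $\eta(x)=v(x-\pi)$ and $A(x)=-\Delta_x/v$. Furthermore,
$$E|A|=\pi(1-\pi)\sum_x\frac{|\Delta_x|}{f_x(\pi)}\le k_0+k_1<1 .$$
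If $d\ne0$ and $EA^2>1$, then $\operatorname{Var}(A)>0$, and Theorem 5.9 gives $\mathcal I_2^{-1}>\mathcal I_1^{-1}$. By Theorem 5.4(a), $\mathcal T$ is spanned by the Bernoulli score. Hence $\tilde s$ is that score, and $\mathcal I_1$ is the Fisher information.

The sign conditions, $k_0+k_1<1$, $d\neq0$ and $EA^2>1$ are all open conditions on the eight numbers. They hold in Example 3.3 with binary data and $c=\mu<1/4$. There $u(0,y)=-2\mu^2$, $u(1,y)=\mu+y-2\mu^2$, $k_0=0$, $k_1<1$ and $EA^2=1/(4\mu)$. ∎

### A.9 Proof of Theorem 6.1

Restrict $\xi$ to a small closed ball around $\xi_*$, on which $\sum_jE_0\sup_\xi|A^{(j)}_j(\xi)|\le\rho'$ for some $\rho'\in(0,1)$. With probability tending to one, $\hat\xi$ lies in this ball.

Let $T_\xi$ be the operator $T$ with coefficients $A^{(j)}(\xi)$, and put $Z(\xi)=\sum_{k\ge0}T_\xi^kw(\xi)$. Uniformly in $\xi$, term $k$ and its derivative are dominated by a variable with mean at most $C(k+1)\rho'^k$. So $Z(\xi)$ is almost surely continuously differentiable, and $Z(\xi)$ and $\partial_\xi Z(\xi)$ have an integrable envelope.

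The difference $\hat Z_t-Z_t(\hat\xi)$ consists of those products in the series that reach back to time $k_0$ or earlier. These have $k\ge(t-k_0)/h$. Hence $\sum_{t\ge1}|\hat Z_t-Z_t(\hat\xi)|=O_P(1)$, and we may replace $\hat Z_t$ by $Z_t(\hat\xi)$.

For each coordinate of $\xi$, $E[\partial_\xi Z(\xi_*)^\top u_0]=0$ by (1). The ergodic theorem and dominated convergence then show that $n^{-1}\sum_t\partial_\xi Z_t(\xi)^\top u_t\to0$ in probability, uniformly over any neighborhoods shrinking to $\xi_*$. Since $\hat\xi-\xi_*=O_P(n^{-1/2})$,
$$n^{-1/2}\sum_t\{Z_t(\hat\xi)-Z_t(\xi_*)\}^\top u_t=o_P(1).$$

The envelope also gives $-n^{-1}\sum_tZ_t(\hat\xi)^\top\dot u_t(\tilde\theta)\to E[Z(\xi_*)^\top d]=E[w^\top\bar d]$, and it controls the Taylor remainder. Finally, $MZ(\xi_*)=w_{-1}^\top\eta_0$. The proof of Theorem 4.1 now gives the expansion, and Theorem 5.8(a) gives the last claim. ∎
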